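# Finite-time vacuum formation and blow-up for the two-dimensional Euler-alignment system

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one dimension, the pressureless Euler-alignment system with a strongly singular kernel is globally regular for all smooth data without vacuum. We show that this is false in two dimensions. For the kernel $|x|^{-2-\alpha}$, with any $\alpha<2$ sufficiently close to $2$, we construct a smooth, compactly supported perturbation of the rest state, with strictly positive density, whose solution blows up in finite time. The density reaches zero at the center of a vortex, and the vorticity there becomes infinite. No external force is applied.

## 1. Introduction

Let $0<\alpha<2$ and $L=(-\Delta)^{\alpha/2}$. The strongly singular Euler-alignment system is

$$
\rho_t+\operatorname{div}(\rho u)=0,\qquad
u_t+u\cdot\nabla u=c_{d,\alpha}\,\mathrm{p.v.}\!\int_{\mathbb R^d}\frac{u(y)-u(x)}{|x-y|^{d+\alpha}}\rho(y)\,dy=-L(\rho u)+uL\rho. \tag{1.1}
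$$

The central regularity question is whether smooth data with $\inf\rho_0>0$ always give global smooth solutions.

**Previous results.**

- In one dimension the answer is yes for periodic data. This is due to Do–Kiselev–Ryzhik–Tan [7] and Shvydkoy–Tadmor [17]. It was extended to general kernels by Kiselev–Tan [10], and to kernels with long-range misalignment by Miao–Tan–Xue [15].
- For periodic unidirectional flows in any dimension the answer is also yes. See Lear–Shvydkoy [11] for $\alpha>1$, Li–Miao–Tan–Xue [12] for $\alpha=1$, and Tan–Xue [19] for $\alpha<1$.
- For general flows with $d\ge2$, global existence is known under smallness assumptions. See Shvydkoy [16] on the torus, and Danchin–Mucha–Peszek–Wróblewski [6] on $\mathbb R^d$ near $(\rho,u)=(1,0)$, with $1<\alpha<2$.
- The known singularities require vacuum in the initial data [1, 18], or a kernel that is not strongly singular [3, 4].

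The multi-dimensional large-data problem is described as open in [12] and, in September 2026, in [19]. We answer it negatively, in the whole-space setting of [6].

**Theorem 1.1.** *There is $\alpha_0\in(1,2)$ such that for every $\alpha\in(\alpha_0,2)$ there are data*

$$\rho_0-1\in C_c^\infty(\mathbb R^2),\qquad \min\rho_0>0,\qquad u_0\in C_c^\infty(\mathbb R^2;\mathbb R^2),$$

*for which the smooth solution of (1.1) has a finite lifespan $T$. For $t<T$, both $\rho-1$ and $u$ lie in every $H^k(\mathbb R^2)$, and $u$ is bounded uniformly up to time $T$. There are exponents $p\in(1,\frac43)$ and $0<\delta<\mu$ such that, with $\ell=(\mu(T-t))^{1/\mu}$,*

$$c\min\{1,\ell+|x|\}^p\le\rho(x,t)\le C\min\{1,\ell+|x|\}^p,$$

*and, as $t\uparrow T$,*

$$\rho(0,t)=(1+o(1))\,\ell^p,\qquad \operatorname{curl}u(0,t)=(2+o(1))\big(\mu(T-t)\big)^{-1-\delta/\mu}.$$

Thus blow-up occurs in the range $\alpha>1$ usually called subcritical. The scaling $(\rho,u)\mapsto(\rho,A^{\alpha-1}u)(Ax,A^\alpha t)$ makes $u_0$ as small as we like in any $C^k$ norm. Adding dummy variables gives singular solutions on $\mathbb R^2\times\mathbb T^{d-2}$ for every $d\ge3$. We do not compute $\alpha_0$, and we make no claim about smaller $\alpha$, the fully periodic problem, or stability of the blow-up.

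**Mechanism and plan.** Alignment does not conserve angular momentum, and it makes a light vortex core spin faster than the heavy fluid around it. Centrifugal force then makes the core lighter still. In the core, alignment balances centrifugal force, and the other inertial terms are negligible.

Section 3 constructs a self-similar solution of this reduced model. Section 4 shows that it has only finitely many unstable directions. Section 5 selects initial data for (1.1) by a degree argument. The last two steps follow a general strategy from blow-up theory [2, 13, 14].

## 2. Preliminaries

From now on $\alpha\ge7/4$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$, and $f\approx g$ for two-sided bounds with positive constants.

### 2.1. Reformulation

Following [3, 7, 17], put $F=(\operatorname{div}u-L\rho)/\rho$, and let $j=\rho u$. Taking the divergence of the velocity equation gives $(\rho F)_t+\operatorname{div}(\rho Fu)=2\det\nabla u$. Substituting $\operatorname{div}u=L\rho+\rho F$ in the equations for $\rho$ and $j$, we obtain

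$$
(\partial_t+u\cdot\nabla)f+\rho(L+F)f=0\quad(f=\rho,\ j),\qquad (\partial_t+u\cdot\nabla)F=\frac{2\det\nabla u}{\rho}. \tag{2.1}
$$

We consider radial $\rho$ and $u=a\,x+\omega\,x^\perp$, with $a,\omega$ functions of $r=|x|$ and $t$. Set $J=\rho a$, $K=\rho\omega$ and $D=r\partial_r$. We identify radial functions with even functions on $\mathbb R$; their Hölder norms in different dimensions are equivalent.

Let $L_n$ denote $(-\Delta)^{\alpha/2}$ acting on radial functions in $\mathbb R^n$. Bochner's relation says that $L(x_if)=x_iL_4f$ in $\mathbb R^2$ for radial $f$. So (2.1) becomes

$$
\begin{aligned}
\mathcal E_\rho&:=\rho_t+aD\rho+\rho(L_2+F)\rho=0,\\
\mathcal E_J&:=J_t+a(D+1)J+\rho(L_4+F)J-\rho\omega^2=0,\\
\mathcal E_K&:=K_t+a(D+2)K+\rho(L_4+F)K=0,\\
\mathcal E_F&:=F_t+aDF-\rho^{-1}(D+2)(a^2+\omega^2)=0.
\end{aligned} \tag{2.2}
$$

The definition of $F$ and the continuity equation read

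$$(L_2+F)\rho=(D+2)a,\qquad \rho_t+(D+2)J=0. \tag{2.3}$$

Homogeneity of $L$, and the fact that it commutes with the divergence, give

$$L_nD=(D+\alpha)L_n,\qquad L_2(D+2)=(D+2)L_4. \tag{2.4}$$

### 2.2. A parabolic estimate and the local theory

**Lemma 2.1.** *Let $k\ge0$ be an integer and $0<\tau\le1$. Let $f$ be a smooth solution of $f_t+\rho Lf=g$ in $B_2\times[0,\tau]\subset\mathbb R^n\times\mathbb R$. Suppose $\rho\ge c>0$ and $\rho$ is bounded in $C^{\max(k,1)}(B_2)$. Then*

$$\sup_t\|f\|_{C^{k+3/2}(B_1)}\le C\|f(0)\|_{C^{k+3/2}(B_2)}+C\tau^{1/7}\sup_t\Big(\|g\|_{C^k(B_2)}+\|f\|_{C^{k+1}(B_2)}+\int\frac{|f|\,dx}{\langle x\rangle^{n+\alpha}}\Big).$$

*Proof.* Multiply $f$ by a cutoff, extend $\rho$, and differentiate $k$ times. The commutators are bounded by the bracket on the right. So we may assume that $k=0$ and that $f$ has compact support. Then $Lf=\operatorname{div}w$ with $\|w\|_\infty\le C\|f\|_{C^1}$.

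Let $f_m=\kappa_m*f$ be the Littlewood–Paley block at frequency $2^m$, $m\ge0$. Integrating by parts in the commutator $[\rho,\kappa_m*]\operatorname{div}w$ gives

$$|\partial_tf_m+\rho Lf_m|\le C(\|g\|_\infty+\|f\|_{C^1}).$$

We use the frequency-localized maximum principle of [20]. Write $f_m=\kappa_m'*f_m$, where $\kappa'_m$ has mean zero and $|\kappa_m'(z)|\le C2^{-m\alpha}|z|^{-n-\alpha}$. At a point where $f_m(x)=\|f_m\|_\infty$,

$$\|f_m\|_\infty=\int\kappa'_m(z)\big(f_m(x-z)-f_m(x)\big)dz\le C2^{-m\alpha}Lf_m(x).$$

The same applies to $-f_m$. Hence

$$\|f_m(t)\|_\infty\le\|f_m(0)\|_\infty+C\min(\tau,2^{-m\alpha})\sup_t(\|g\|_\infty+\|f\|_{C^1}).$$

Multiply by $2^{3m/2}$ and use $1-\frac3{2\alpha}\ge\frac17$. For the low frequencies, integrate the equation in time. ∎

Let $\mathcal S$ be the class of pairs with $\rho\in C_b^\infty(\mathbb R^2)$, $\inf\rho>0$ and $\langle x\rangle^2u\in C_b^\infty(\mathbb R^2)$.

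**Lemma 2.2.** *Data in $\mathcal S$ generate a unique maximal solution of (1.1) in $\mathcal S$, depending continuously on the data. It continues as long as $\|1/\rho\|_\infty$, $\|\rho\|_{C^3}$, $\|\langle x\rangle^2j\|_{C^3}$ and $\|F\|_{C^2}$ stay bounded.*

*Proof.* Regard (2.1) as a system for $(\rho,j,F)$, with $u=j/\rho$, and iterate. The new $\rho$ and $j$ solve $f_t+\rho Lf=g$, with the coefficient and $g=-u\cdot\nabla f-\rho Ff$ taken from the previous iterate. The new $F$ solves the linear transport equation. The linear parabolic problems are solvable by vanishing viscosity, which does not affect Lemma 2.1.

Apply Lemma 2.1 on all unit balls; its tail integral preserves the weight $\langle x\rangle^{-2}$. For a short time, the iterates are bounded in $C^{7/2}\times\langle x\rangle^{-2}C^{7/2}\times C^2$ and contract in the same space with two derivatives fewer.

Suppose $k\ge2$, $(\rho,j)$ is bounded with $k+1$ derivatives, and $F$ is bounded with $k$ derivatives. Then the estimates for $(\rho,j)$ with $k+\frac52$ derivatives and $F$ with $k+1$ derivatives are linear in those norms. This gives smoothness and the continuation criterion. Continuous dependence follows by interpolation.

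Finally, $G=\rho F-\operatorname{div}u+L\rho$ satisfies $G_t+\operatorname{div}(uG)+L(\rho G)+\rho FG=0$. The maximum principle for $\rho G$ shows that $G$ stays zero. Then (2.1) implies (1.1). ∎

By uniqueness, rotational symmetry is preserved.

### 2.3. Weighted spaces

Let $X^k_e$ be the space of even functions with finite norm

$$\|f\|_{k,e}=\sup_y\,\langle y\rangle^{-e}\big\|f(y+\tfrac12\langle y\rangle\,\cdot)\big\|_{C^k[-1,1]},$$

and let $X_e^\infty=\bigcap_kX^k_e$. We use three standard facts. They hold uniformly for $\frac74\le\alpha\le2$ and $0\le e\le\frac32$, for $n\in\{2,4\}$ and each integer $k\ge0$.

- **(F1)** If $f\in X^0_e$ and $L_nf\in X^k_{e-\alpha}$, then $f\in X_e^{k+3/2}$, with the corresponding bound. This is interior regularity, rescaled.
- **(F2)** $L_n$ maps $X_e^{k+2}$ to $X^k_{e-\alpha}$. As $\alpha\to2$, $\langle y\rangle^{\alpha-e}L_nf\to-\langle y\rangle^{2-e}\Delta f$, uniformly in $y$ and for $f$ in bounded subsets of $X^3_e$. This follows by Taylor expansion in the singular integral.
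- **(F3)** If $f\in X^0_e$ and $L_nf=0$, then $f$ is constant. Indeed, entire $\alpha$-harmonic functions with this growth are affine [9].

## 3. The profile

Let $\dot\ell=-\ell^{1-\mu}$ and $y=r/\ell$, and consider

$$\rho^*=\ell^pR(y),\qquad J^*=\ell^hH(y),\qquad K^*=\ell^qS(y),\qquad F^*=\ell^{-\alpha}\Phi(y), \tag{3.1}$$

where

$$\mu=3p-2q-\alpha,\qquad h=p-\mu,\qquad \delta=h-q,\qquad\text{so that}\quad 2\delta=\alpha-p-\mu. \tag{3.2}$$

We also write $D=y\partial_y$. Then $\partial_t[\ell^ef(y)]=\ell^{e-\mu}(D-e)f$. Insert (3.1) in (2.2)–(2.3) and drop the terms of relative size $\ell^{2\delta}$. With $\Omega=S/R$, we get

$$(D-p)R+(D+2)H=0,\qquad (D+\alpha)\Phi+\frac HRD\Phi=\frac{(D+2)\Omega^2}R, \tag{3.3}$$

$$(L_4+\Phi)S=0,\qquad (L_4+\Phi)H=\Omega^2, \tag{3.4}$$

$$(L_2+\Phi)R=0. \tag{3.5}$$

We normalize $R(0)=S(0)=1$, so that $H(0)=p/2$.

**Proposition 3.1.** *For every $\alpha<2$ close to $2$ there are $p\in(1,\frac43)$, $q$ and $b$ with*

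$$0<b<\delta,\qquad \delta+b<\mu<q,\qquad p+b<\tfrac32,\qquad p-q<1,$$

*and a solution of (3.3)–(3.5) with the following properties.*

1. *$R\in X_p^\infty$, $H\in X_h^\infty$, $S\in X_q^\infty$ and $\Phi\in X^\infty_{-\alpha}$. Moreover $R\approx R+H\approx\langle y\rangle^p$, $S\approx\langle y\rangle^q$ and $\Phi\approx\langle y\rangle^{-\alpha}$.*
2. *The functions $R_1=(D-p)R$, $H_1=(D-h)H$, $S_1=(D-q)S$ and $\Phi_1=(D+\alpha)\Phi$ lie in the same respective spaces, with the subscript lowered by $\mu$.*
3. *Let $\Psi$ be smooth, with $\|\Psi-\Phi\|_{0,-\alpha}$ small. For $g\in X^0_{e-\alpha}$, the equation $(L_n+\Psi)f=g$ has, with uniform bounds:*
   - **(A)** *exactly one solution in $X_e^0$ with prescribed $f(0)$, if $(n,e)$ is $(2,p+b)$, $(4,q+b)$, $(4,h)$ or $(4,h+b)$;*
   - **(B)** *exactly one solution in $X_e^0$, if $(n,e)=(2,0)$, or if $n=4$ and $0\le e\le h-\mu+b$.*

The bound on $H_1$ selects $p$. In general $H$ contains a term $y^q$ at infinity, and $q>h-\mu$. Such a term would require the surrounding flow to vary like $(T-t)^{\delta/\mu}$. We will choose $p$ so that it is absent.

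### 3.1. Two reductions

Given $S$ and $H$, equations (3.3) can be integrated. With $M=R+H$ and $\beta=\alpha/(p+2)$, their regular solution is

$$
\begin{aligned}
M(y)&=1+\frac p2-(p+2)\int_0^1\big(H(ty)-H(0)\big)\,t^{-p-1}dt,\\
\Phi(y)&=\frac{\Omega^2}M+(p+2-\alpha)M^{-\beta}\int_0^1t^{2\beta-1}\big(M^{\beta-2}R\,\Omega^2\big)(ty)\,dt.
\end{aligned} \tag{3.6}
$$

Indeed, the first equation is $(D-p)M=-(p+2)H$. It says that $m=y^2M/(p+2)$ satisfies $Dm=y^2R$. In the variable $m$, the second equation is

$$\alpha\Phi+(p+2)m\,\partial_m\Phi=\partial_m(y^2\Omega^2). \tag{3.7}$$

Next, (3.5) follows from (3.3)–(3.4). Apply $D+2$ to the equation for $H$, and use (2.4) and (3.3). The result is $(D+\alpha-p)[(L_2+\Phi)R]=0$. The bracket is bounded at $0$ and $\alpha>p$, so it vanishes.

### 3.2. The limiting case $\alpha=2$

Put

$$\gamma=\sqrt{1+p^2}-p,\qquad q_0=p+\gamma-1,\qquad \mu_0=p-2\gamma,\qquad h_0=2\gamma,\qquad \delta_0=1+\gamma-p.$$

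These exponents satisfy (3.2) with $\alpha=2$. Let $p_*=1.085\ldots$ be the solution of $2p=1+3\gamma$. Then $\delta_0=\mu_0>0$ at $p_*$, and $\delta_0=0$ at $\frac43$. In between, $0<\delta_0<\mu_0<q_0$.

**Lemma 3.2.** *For $\alpha=2$ and $p\in[p_*,\frac43]$, system (3.3)–(3.5) has a global smooth solution, depending continuously on $p$. It satisfies $R\approx M\approx\langle y\rangle^p$, $S\approx\langle y\rangle^{q_0}$ and $\Phi\approx\langle y\rangle^{-2}$. For $p<\frac43$ we have $H=O(\langle y\rangle^{h_0})$, locally uniformly in $p$. The limit*

$$\mathsf C(p)=\lim_{y\to\infty}\frac{(D-h_0)H}{S}$$

*exists and is continuous on $(p_*,\frac43]$. Moreover $\mathsf C(\frac43)<0$, and $\mathsf C(p)\to+\infty$ as $p\downarrow p_*$.*

*Proof.* **Existence.** For $\alpha=2$, (3.4) and (3.6) form a Volterra system. Inverting the radial Laplacian gains a factor $y^2$. On a short interval, the system is therefore a contraction for $(S-1,H-\frac p2)$ in the norm $\sup y^{-3/2}|\cdot|$. Its solution is smooth by bootstrapping. As long as it exists, $\Phi>0$ by (3.6), and $R$ is increasing by (3.5).

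Let $w=y\Omega$. Equations (3.5), (3.7) and the first equation in (3.4) give

$$D^2R=\Phi\,Dm,\qquad (p+2)m\Phi=p\,DR+w^2,\qquad D(R^2Dw)=R^2w.$$

Set $\theta=p/(p+2)\le\frac25$ and

$$P=\frac{DR}R,\qquad Y=\frac{Dm}m,\qquad \Gamma=\frac{Dw}w,\qquad Z=\frac{w^2}{(p+2)DR}.$$

Then

$$
\begin{aligned}
DP&=P\,[Y(\theta+Z)-P],& DY&=Y\,[P+2-Y],\\
D\Gamma&=1-\Gamma^2-2P\Gamma,& DZ&=Z\,[2\Gamma-Y(\theta+Z)],
\end{aligned} \tag{3.8}
$$

and $(P,Y,\Gamma,Z)\to(0,2,1,1-\theta)$ as $y\to0$.

Since $R$ increases, $P>0$ and $Y\ge2$. It follows from (3.8) that $0<\Gamma\le1$ and $0<Z\le1-\theta$. Hence $D\log(PY)\le2$, and the solution is global.

**Convergence.** The lower limits at infinity satisfy $\underline P\ge\theta\underline Y$ and $\underline Y\ge\underline P+2$. Thus $\underline P\ge p$ and $\underline Y\ge p+2$. Therefore $\limsup\Gamma\le\gamma$ and $\limsup D\log Z\le2\gamma-p<0$, so $Z\to0$.

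Once $\theta+Z\le\frac12$, the quantity $\max(\frac32P,Y)$ decreases whenever it exceeds $6$. So the upper limits are finite, and they satisfy $\overline P\le\theta\overline Y$ and $\overline Y\le\overline P+2$. We conclude that

$$U:=(P-p,\ Y-p-2,\ \Gamma-\gamma,\ Z)\to0.$$

The eigenvalues of (3.8) at this equilibrium are

$$-\mu_0,\qquad -(\mu_0+\delta_0),\qquad -(2p+1+\gamma),\qquad -2(p+\gamma).$$

Hence $U=O(y^{c-\mu_0})$ for every $c>0$, uniformly in $p$. Consequently $y^{-p}R$, $y^{-\gamma}w$ and $y^{\mu_0}Z$ have positive limits, continuous in $p$. This gives the bounds on $R$, $M$, $S$ and $\Phi$.

**The function $\mathsf C$.** By (3.4), $V=-D(H/S)$ satisfies

$$DV+2(P+\Gamma)V=yw/R. \tag{3.9}$$

The right side is $y^{\delta_0}$ times a function with a positive limit. So $y^{-\delta_0}V\to\kappa>0$, and $(D-\delta_0)V=O(y^{\delta_0-\mu_0+c})$. This gives the bound on $H$. Since also $(D-q_0)S/S=O(y^{c-\mu_0})$, for $p>p_*$ we obtain

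$$\mathsf C(p)=\lim_{y\to\infty}(D-\delta_0)\frac HS=-\frac{\delta_0p}2-\int_0^\infty(D-\delta_0)V\,\frac{dy}y. \tag{3.10}$$

This is continuous in $p$, and $\mathsf C(\frac43)=-\kappa<0$.

For $p$ near $p_*$, the eigenvalue $-\mu_0$ is uniformly separated from the others. Thus, for some fixed $c>0$,

$$U=(P_1,Y_1,\Gamma_1,1)\,Z+O(y^{-\mu_0-c}),$$

where the vector is the corresponding eigenvector. With $\sigma=1+p+3\gamma$, linearizing (3.8) gives

$$P_1=\frac{p(p+2)(p+2-\mu_0)}{\delta_0\sigma}>0,\qquad \Gamma_1=-\frac{2\gamma P_1}{2p+2\gamma-\mu_0}<0.$$

Integrating $D\log(yw/R)=1+\Gamma-P$, we find

$$yw/R=\sigma\kappa\,y^{\delta_0}\Big(1+\frac{P_1-\Gamma_1}{\mu_0}Z+O(y^{-\mu_0-c})\Big).$$

Substitution in (3.9) now yields

$$(D-\delta_0)V=-\kappa\,\frac{(\sigma-2\mu_0)P_1-(\sigma+2\mu_0)\Gamma_1}{\sigma-\mu_0}\,y^{\delta_0}Z+O(y^{\delta_0-\mu_0-c}).$$

The fraction is positive, because $\sigma>2\mu_0$. Also $y^{\delta_0}Z\approx y^{\delta_0-\mu_0}$. By (3.10), $\mathsf C(p)\ge c'/(\mu_0-\delta_0)-C$, which tends to $+\infty$ as $p\downarrow p_*$. ∎

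Denote this solution by $(R_0,H_0,S_0,\Phi_0)$. Fix a compact interval $\mathcal P\subset(p_*,\frac43)$ at whose endpoints $\mathsf C$ has opposite signs. Fix $\varepsilon>0$ such that, on $\mathcal P$,

$$100\varepsilon<\min\{\delta_0,\ \mu_0-\delta_0,\ q_0-\mu_0,\ \tfrac32-p\}.$$

### 3.3. Elliptic theory for $\alpha$ near $2$

Put $(f_0,e_0)=(R_0,p)$ if $n=2$, and $(f_0,e_0)=(S_0,q_0)$ if $n=4$. Then $(-\Delta+\Phi_0)f_0=0$ in $\mathbb R^n$, and $f_0\approx\langle y\rangle^{e_0}$. Let $\dot X_e$ be the space of continuous functions on $[0,\infty)$ with $|f|\le Cy^{3/2}\langle y\rangle^{e-3/2}$.

**Lemma 3.3.** *Let $p\in\mathcal P$, and let $2-\alpha\ge0$ and $\sup|\langle y\rangle^\alpha\Psi-\langle y\rangle^2\Phi_0|$ be sufficiently small. Consider $(L_n+\Psi)f=g$ with $g\in X^0_{e-\alpha}$.*

*(a) If $e_0+\varepsilon\le e\le\frac32$, there is exactly one solution in $X^0_e$ with prescribed $f(0)$. It satisfies $f-f(0)\in\dot X_e$.*

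*(b) If $0\le e\le e_0-\varepsilon$ and $\Psi$ is smooth, there is exactly one solution in $X^0_e$.*

*The solution operators are uniformly bounded.*

*Proof.* (a) Let $N_\alpha$ be the fundamental solution of $L$ in $\mathbb R^n$, and let $e_1$ be a unit vector. Define

$$I_\alpha g(y)=y^\alpha\int_0^\infty k_\alpha(t)g(ty)\,dt,\qquad k_\alpha(t)=t^{n-1}\int_{\mathbb S^{n-1}}\big(N_\alpha(e_1-t\vartheta)-N_\alpha(t\vartheta)\big)d\vartheta.$$

This is the Riesz potential, normalized to vanish at $0$. The kernel is continuous in $\alpha\in[\frac74,2]$, because $\nabla N_\alpha$ is. Uniformly in $\alpha$,

$$|k_\alpha(t)|\le Ct^{\alpha-1}(1+|\log t|)\quad(t\le1),\qquad |k_\alpha(t)|\le Ct^{\alpha-3}\quad(t\ge1).$$

The second bound holds because the linear Taylor term has zero spherical mean.

It follows that $I_\alpha:X^0_{e-\alpha}\to\dot X_e$ is bounded and that $L_nI_\alpha g=g$. By dominated convergence, $I_\alpha$ is norm-continuous in $(\alpha,e)$, once the spaces are identified by dividing by their weights.

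By (F3), our problem is equivalent to $f+I_\alpha(\Psi f)=f(0)+I_\alpha g$. For $\alpha=2$ and $\Psi=\Phi_0$, its unique solution is

$$f(y)=f_0(y)\Big(f(0)-\int_0^y\frac{dt}{t^{n-1}f_0(t)^2}\int_0^t\tau^{n-1}f_0(\tau)g(\tau)\,d\tau\Big).$$

This lies in $X^0_e$ because $e>e_0$. So $1+I_2\Phi_0$ is invertible on $X_e^0$, and so is the nearby operator $1+I_\alpha\Psi$.

(b) For $0\le e\le e_0-\varepsilon/2$, put $B=f_0^{e/e_0}$. Concavity gives $(-\Delta+\Phi_0)B\ge(1-e/e_0)\Phi_0B$. By (F2),

$$(L_n+\Psi)B\ge c\langle y\rangle^{e-\alpha}.$$

Since $\Psi>0$, we can solve the Dirichlet problem on large balls, bound the solutions by a multiple of $B$, and pass to the limit. For uniqueness, compare with arbitrarily small multiples of the barrier with exponent $e_0-\varepsilon/2$. ∎

### 3.4. Proof of Proposition 3.1

**Step 1: a family of profiles.** Let $(S-1,H-\frac p2)\in\dot X_{q_0+2\varepsilon}\times\dot X_{h_0+4\varepsilon}$ be close to $(S_0-1,H_0-\frac p2)$. Define $M$, $R$ and $\Phi$ by (3.6). Then $M\approx R\approx\langle y\rangle^p$ and $\Phi\approx\langle y\rangle^{-\alpha}$. Here we use $h_0+4\varepsilon<p<\frac32$, and the fact that $M^{\beta-2}R\Omega^2=O(\langle y\rangle^{-2\beta-\mu_0+4\varepsilon})$.

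Using Lemma 3.3(a), define $\mathcal T(S,H)=(S',H')$ by

$$
\begin{aligned}
(L_4+\Phi)S'&=0,& S'(0)&=1,& S'&\in X^0_{q_0+\varepsilon},\\
(L_4+\Phi)H'&=(S'/R)^2,& H'(0)&=p/2,& H'&\in X^0_{h_0+3\varepsilon}.
\end{aligned}
$$

After dividing by the weights, $\mathcal T$ and its derivative in $(S,H)$ are jointly continuous in $(\alpha,p,S,H)$, up to $\alpha=2$.

At $\alpha=2$, the pair $(S_0,H_0)$ is a fixed point. The derivative of $\mathcal T$ there is compact: its outputs are locally $C^1$, vanish to second order at $0$, and have strictly lower growth at infinity. It does not have the eigenvalue $1$. Indeed, an eigenvector would vanish near $0$ by the Volterra contraction, and then everywhere by ODE uniqueness.

The implicit function theorem now gives fixed points depending continuously on $p\in\mathcal P$ and on $\alpha\le2$ near $2$.

By (F1), $S$ and $H$ have regularity $C^{3/2}$. Formulas (3.6) preserve weighted $C^k$ regularity for $k\ge\frac32>p$. Iterating (F1), we get

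$$R\in X^\infty_p,\qquad \Phi\in X^\infty_{-\alpha},\qquad S\in X^\infty_{q_0+\varepsilon},\qquad H\in X^\infty_{h_0+3\varepsilon},$$

with uniform bounds. By (3.3), $R_1\in X^\infty_{h_0+3\varepsilon}$ and $\Phi_1\in X^\infty_{-\alpha-\mu_0+3\varepsilon}$.

**Step 2: the exponent $q$.** For the moment, *define* $S_1\in X^\infty_{q_0-\mu_0+4\varepsilon}$ and $H_1\in X^\infty_{h_0-\mu_0+6\varepsilon}$ as the solutions, given by Lemma 3.3(b), of

$$(L_4+\Phi)S_1=-\Phi_1S,\qquad (L_4+\Phi)H_1=-\Phi_1H+\frac{2SS_1}{R^2}-\frac{2S^2R_1}{R^3}. \tag{3.11}$$

By uniform bounds and uniqueness, $S_1(0)$ and $H_1(0)$ are continuous in $(\alpha,p)$.

Applying $D+\alpha$ to the first equation in (3.4) shows that $DS$ solves the same equation as $S_1$. By uniqueness in Lemma 3.3(a),

$$(D-q)S=S_1,\qquad q:=-S_1(0).$$

At $\alpha=2$ we have $q=q_0$. Define $\mu,h,\delta$ by (3.2). For $\alpha$ near $2$, all four exponents are within $\varepsilon/10$ of their limiting values.

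We have $D(y^{-q}S)=O(y^{-\mu_0/2})$ at infinity, uniformly, and $S\to S_0$ on compact sets as $\alpha\to2$. Hence $S\approx\langle y\rangle^q$.

**Step 3: the choice of $p$.** Apply $D+\alpha-h$ to the second equation in (3.4). Since $h-\alpha=2(q-p)$, the function $(D-h)H$ solves the same equation as $H_1$. Therefore

$$(D-h)H=H_1+\mathsf C(\alpha,p)\,S,\qquad \mathsf C(\alpha,p):=-hp/2-H_1(0).$$

This coefficient is continuous, and $\mathsf C(2,p)=\mathsf C(p)$ because $H_1=o(S)$. For each $\alpha$ near $2$, the intermediate value theorem gives $p\in\mathcal P$ with $\mathsf C(\alpha,p)=0$.

For this $p$, integrating $(D-h)H=H_1$ gives $H\in X_h^\infty$. Likewise $S\in X^\infty_q$. Inserting these sharp bounds in (3.3) and (3.11) proves property 2. Property 3 is Lemma 3.3, with $b=2\varepsilon$. ∎

From now on, $\alpha<2$ and the profile are fixed.

## 4. The linearized reduced model

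A tilde denotes a first variation at the profile, and $s=-\log\ell$. The linearized reduced model is

$$(L_2+\Phi)\tilde R=-\tilde\Phi R,\qquad (L_4+\Phi)\tilde S=-\tilde\Phi S,\qquad (L_4+\Phi)\tilde H=-\tilde\Phi H+2\Omega\tilde\Omega, \tag{4.1}$$

$$(\partial_s+D-p)\tilde R+(D+2)\tilde H=0,\qquad \Big(\partial_s+\big(1+\tfrac HR\big)D+\alpha\Big)\tilde\Phi=\mathcal K, \tag{4.2}$$

where $\mathcal K=-(H/R)^{\sim}D\Phi+\big(R^{-1}(D+2)\Omega^2\big)^{\sim}$.

Let $\mathcal X$ be the product of the closure of the even $C_c^\infty$ functions in $X^1_{b-\alpha}$ with $\mathbb R^3$. By (A) and (F1), a state

$$z=(\tilde\Phi,\tilde R(0),\tilde H(0),\tilde S(0))\in\mathcal X$$

determines unique solutions $\tilde R\in X^{5/2}_{p+b}$, $\tilde S\in X^{5/2}_{q+b}$ and $\tilde H\in X^{5/2}_{h+b}$ of (4.1).

We call a continuous path $z(s)$ in $\mathcal X$ a **$\nu$-solution** if $\|z(s)\|\le Ce^{-\nu s}$, the associated functions satisfy (4.2), and

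$$\tilde S_1:=(\partial_s+D-q)\tilde S=O(\langle y\rangle^{q-\mu+b}),\qquad \tilde H_1:=(\partial_s+D-h)\tilde H=O(\langle y\rangle^{h-\mu+b}), \tag{4.3}$$

locally uniformly in $s$. Time derivatives are taken in the weak sense.

**Proposition 4.1.** *There are arbitrarily small $\nu>0$ with the following property. There exist a finite-dimensional space $E\subset C_c^\infty\times\mathbb R^3$ and a bounded projection $\Pi:\mathcal X\to E$ such that a $\nu$-solution on a closed interval vanishes whenever*

- *$z\in E$ at the left endpoint, if that endpoint is finite, and*
- *$\Pi z=0$ at the right endpoint, if that endpoint is finite.*

*Proof.* We first show that $\nu$-solutions are orbits of a semigroup.

The map $z\mapsto\mathcal K$ is bounded from $\mathcal X$ to $X^{3/2}_{b-\alpha-\mu}$. It is therefore compact into the first factor of $\mathcal X$. By (4.2), the functions

$$\tilde\Phi_1:=(\partial_s+D+\alpha)\tilde\Phi=\mathcal K-\tfrac HRD\tilde\Phi,\qquad \tilde R_1:=(\partial_s+D-p)\tilde R=-(D+2)\tilde H$$

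are bounded linear functions of $z$, with values in $X^0_{b-\alpha-\mu}$ and $X^0_{h+b}$.

Apply $\partial_s+D+\alpha-q$ and $\partial_s+D+\alpha-h$ to the last two equations of (4.1). This gives the first variations of (3.11), for example

$$(L_4+\Phi)\tilde S_1=-\Phi_1\tilde S-\tilde\Phi_1S-\tilde\Phi S_1.$$

The two right sides lie in $X^0_{q-\mu+b-\alpha}$ and $X^0_{h-\mu+b-\alpha}$. By (4.3) and (B), first $\tilde S_1$ and then $\tilde H_1$ are bounded linear functions of $z$. At $y=0$ we have

$$\partial_s\tilde R=p\tilde R-2\tilde H,\qquad \partial_s\tilde H=h\tilde H+\tilde H_1,\qquad \partial_s\tilde S=q\tilde S+\tilde S_1.$$

Thus $z$ is a mild solution of $z'=\mathcal Az$. Here $\mathcal A$ is a compact perturbation of the operator that acts as $-(1+H/R)D-\alpha$ on the first factor and as $-b$ on $\mathbb R^3$.

This transport operator generates the strongly continuous semigroup $f\mapsto e^{-\alpha s}f\circ\phi_{-s}$, where $\phi_s$ is the flow of $y(1+H/R)$. We have $1+H/R\approx1$ and $H/R=O(\langle y\rangle^{-\mu})$. So, for $s\ge0$,

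$$\langle y\rangle\le Ce^s\langle\phi_{-s}(y)\rangle,\qquad \partial_y\phi_{-s}(y)\approx\frac{\phi_{-s}(y)}y\le\frac{\langle\phi_{-s}(y)\rangle}{\langle y\rangle}.$$

The norm of this semigroup on $X^1_{b-\alpha}$ is therefore at most $Ce^{-bs}$.

A compact perturbation of the generator preserves the essential growth bound. In any closed half-plane to the right of that bound, the spectrum consists of finitely many eigenvalues of finite multiplicity [8, §IV.2 and §V.3]. Hence, for all but finitely many $\nu\in(0,b/2)$, there are a finite-rank spectral projection $\Pi_0$ and $c>0$ such that

$$\|e^{s\mathcal A}(1-\Pi_0)\|\le Ce^{-(\nu+c)s},\qquad \|e^{-s\mathcal A}\Pi_0\|\le Ce^{(\nu-c)s}\qquad(s\ge0).$$

By density, choose $E\subset C_c^\infty\times\mathbb R^3$ that $\Pi_0$ maps isomorphically onto $\operatorname{ran}\Pi_0$. Put $\Pi=(\Pi_0|_E)^{-1}\Pi_0$.

Now let $z$ be as in the statement. Then $\Pi_0z\equiv0$. This follows from the condition at a finite right endpoint, and from the second estimate if that endpoint is $+\infty$. If the left endpoint is finite, then $z\in E\cap\ker\Pi_0=\{0\}$ there. If it is $-\infty$, the first estimate gives $z\equiv0$. ∎

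Fix $\nu$, $E$ and $\Pi$, with $\nu<b$ and

$$3\nu<\frac{2\delta b}{\alpha-p}. \tag{4.4}$$

## 5. Construction of the singular solution

We place the singularity at $t=0$, so that $\ell=(\mu|t|)^{1/\mu}$ and $dt=\ell^\mu ds$. We start at a time $t_0<0$ at which $\ell_0=\ell(t_0)$ is small. All constants are independent of $\ell_0$, and $o(1)$ refers to $\ell_0\to0$. Put

$$\lambda=\min\{1,\ell+r\},\qquad \zeta=\langle r\rangle^{-3},\qquad \|f\|_{k;W}=\max_{i\le k}\ \sup_r\frac{\lambda^i|\partial_r^if|}{W}.$$

We write $f=O_k(W)$ if this norm is bounded.

### 5.1. The approximate solution and the data

Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Set

$$\rho^0=\chi\rho^*+1-\chi,\qquad J^0=\chi J^*,\qquad K^0=\chi K^*, \tag{5.1}$$

and define $F^0$ by the first identity in (2.3). By Proposition 3.1, for every $k$,

$$\rho^0\approx\lambda^p,\quad \rho^0=O_k(\lambda^p),\quad J^0=O_k(\lambda^h\zeta),\quad K^0=O_k(\lambda^q\zeta),\quad F^0=O_k(\lambda^{-\alpha}),$$

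$$F^0-\chi F^*=O_k(\lambda^{2\delta-\alpha}). \tag{5.2}$$

To see (5.2), note that for $r\le\frac12$,

$$F^0-F^*=\frac{(D+2)a^0-L_2(\rho^0-\rho^*)}{\rho^0}.$$

The nonlocal term is smooth and bounded there, and $2\delta-\alpha=-p-\mu$.

By property 2 of Proposition 3.1, one time derivative costs a factor $\lambda^{-\mu}$ in each of these bounds. A second time derivative of $J^0$ or $K^0$ costs at most a further factor $\ell^{-\mu}$.

Let $\mathcal E^0$ denote the residuals of (5.1) in (2.2). The function $\mathcal E_\rho^0=\rho^0_t+(D+2)J^0$ is $O_k(1)$ and is supported in $1\le r\le2$. By (3.3), (3.4) and (5.2),

$$
\begin{gathered}
\mathcal E^0_J=O_k(\lambda^{h-\mu}\zeta),\qquad \mathcal E^0_K=O_k(\lambda^{q-\mu}\zeta),\qquad \mathcal E_F^0=O_k(\lambda^{2\delta-\alpha-\mu}),\\
\partial_t\mathcal E^0_J=O(\ell^{-\mu}\lambda^{h-\mu}\zeta),\qquad \partial_t\mathcal E^0_K=O(\ell^{-\mu}\lambda^{q-\mu}\zeta).
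\end{gathered} \tag{5.3}
$$

For example, for $r\le\frac12$,

$$\mathcal E^0_K=K^0_t+a^0(D+2)K^0+\rho^0(F^0-F^*)K^0+\rho^0L_4(K^0-K^*).$$

We now define a family of data. For $\xi=(\psi,c_R,c_H,c_S)\in E$ with $|\xi|\le1$, put $\Phi^\xi=\Phi+\ell_0^\nu\psi$. Solve (3.4)–(3.5) with this potential and with

$$R^\xi(0)=1+\ell_0^\nu c_R,\qquad H^\xi(0)=\tfrac p2+\ell_0^\nu c_H,\qquad S^\xi(0)=1+\ell_0^\nu c_S.$$

Explicitly, $R^\xi$ is a constant multiple of $R+f$, where $f$ is the bounded solution of $(L_2+\Phi^\xi)f=-\ell_0^\nu\psi R$ given by (B). The same construction gives $S^\xi$. Then (A), with $e=h$, gives $H^\xi$. For every $k$,

$$\|R^\xi-R\|_{k,p}+\|H^\xi-H\|_{k,h}+\|S^\xi-S\|_{k,q}\le C_k\ell_0^\nu|\xi|.$$

Define the data at time $t_0$ by (3.1) and (5.1), using $(R^\xi,H^\xi,S^\xi)$. These data are smooth, have positive density, and equal the rest state $(1,0)$ for $r\ge2$.

Let $(\rho,J,K,F)$ be the resulting solution of (1.1). A hat denotes the difference from the approximate solution, so $\hat\rho=\rho-\rho^0$. Define

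$$N(t)=\|\hat\rho\|_{3;\lambda^{p+\nu}}+\|\hat J\|_{3;\lambda^{h+\nu}\zeta}+\|\hat K\|_{3;\lambda^{q+\nu}\zeta}+\|\hat F\|_{2;\lambda^{\nu-\alpha}},$$

$$z(t)=\big(\ell^\alpha(\chi\hat F)(\ell\,\cdot),\ \ell^{-p}\hat\rho(0),\ \ell^{-h}\hat J(0),\ \ell^{-q}\hat K(0)\big)\in\mathcal X.$$

The computation leading to (5.2) gives

$$\hat F(t_0)=\ell_0^{\nu-\alpha}\psi(r/\ell_0)+O_k(\ell_0^\nu|\xi|\lambda^{2\delta-\alpha}).$$

Consequently,

$$N(t_0)\le C|\xi|,\qquad \|\ell_0^{-\nu}z(t_0)-\xi\|_{\mathcal X}\le C\ell_0^b|\xi|. \tag{5.4}$$

The first bound holds with any number of derivatives. Since the perturbed profiles solve (3.4)–(3.5) exactly, (2.2) also gives

$$\partial_t\hat J(t_0)=O(\lambda^{h-\mu}\zeta),\qquad \partial_t\hat K(t_0)=O(\lambda^{q-\mu}\zeta). \tag{5.5}$$

### 5.2. The a priori estimate

Fix $\eta>0$ so small that $N\le\eta$ implies $\rho\ge\rho^0/2$.

**Proposition 5.1.** *Consider a sequence of these solutions with $\ell_0\to0$ and $|\xi|\le1$. Suppose each exists on an interval $[t_0,\bar t\,]\subset(-\infty,0)$, satisfies $N\le\eta$ there, and has $\Pi z(\bar t\,)=0$. Then $\xi\to0$ and $\sup_{[t_0,\bar t]}N\to0$.*

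*Proof.*

**Step 1: extra regularity.** Subtract the equations for the approximate solution from (2.2)–(2.3). Use $N\le\eta$, (5.3) and $\lambda^{-\mu}=\lambda^{p-\alpha+2\delta}$. For

$$(f,W,n)=(\hat\rho,\lambda^{p+\nu},2),\qquad(\hat J,\lambda^{h+\nu}\zeta,4),\qquad(\hat K,\lambda^{q+\nu}\zeta,4),$$

we obtain

$$f_t+\rho L_nf=O_2(\lambda^{p-\alpha}W).$$

We also obtain

$$\partial_t\hat\rho=O(\lambda^{p-\mu+\nu}),\qquad \partial_t\hat F=O(\lambda^{-\alpha-\mu+\nu}). \tag{5.6}$$

Fix a space-time point, and let $\lambda_*$ be the value of $\lambda$ there. Consider the backward cylinder of radius $\lambda_*/2$ and duration $\lambda_*^{\alpha-p}$. Since $\alpha-p>\mu$, we have $\lambda\approx\lambda_*$ on this cylinder.

Rescale it to unit size and apply Lemma 2.1 with $k=2$. Use (5.4) if the cylinder reaches $t_0$, and a cutoff in time otherwise. The tails are controlled because the exponents of $\lambda$ in $W$ lie in $[0,\frac32]$, and because $\zeta*\langle\cdot\rangle^{-4-\alpha}\le C\zeta$ in $\mathbb R^4$.

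Thus $\hat\rho$, $\hat J$ and $\hat K$ are bounded in the $C^{7/2}$ versions of their weighted norms.

**Step 2: time derivatives of the momentum.** Put

$$\Theta=\ell^{-\mu}+\lambda^{p-\alpha},\qquad w=\ell^{\nu-b}\lambda^b\ge\lambda^\nu,\qquad \varphi(t)=(\ell/\ell_0)^{\ell_0^{-2\nu}}.$$

The function $\varphi$ accounts for a short initial layer. It satisfies

$$\int_{t\ge t_0}\varphi\,\ell^{-\nu}ds\le C\ell_0^\nu. \tag{5.7}$$

We claim that

$$|\partial_t\hat J|\le C\lambda^{h-\mu}\zeta\,(w+\varphi),\qquad |\partial_t\hat K|\le C\lambda^{q-\mu}\zeta\,(w+\varphi). \tag{5.8}$$

First note that, uniformly in space and time,

$$\lambda^{-\mu}=o(\Theta),\qquad \ell^{-\mu-2\nu}=o(\Theta w). \tag{5.9}$$

The first relation holds because $\lambda^{-\mu}/\Theta\le\min\{\lambda^{2\delta},(\ell/\lambda)^\mu\}$. For the second, let $\vartheta=b/(\alpha-p)$. Then $\Theta\ge\ell^{-\mu(1-\vartheta)}\lambda^{-b}$, so $\Theta w\ge\ell^{-\mu+\nu-2\delta\vartheta}$. Now use (4.4).

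*Barriers.* Let $\mathcal L=\partial_t+aD+\rho(L_4+F)$. For $0<e<q$, set

$$B_e=\chi\,(K^*)^{e/q}+(1-\chi)\zeta\approx\lambda^e\zeta.$$

By concavity, as in the Córdoba–Córdoba inequality [5],

$$(L_4+\Phi)S^{e/q}\ge(1-e/q)\,\Phi S^{e/q}.$$

Moreover $|\partial_tB_e|+|aDB_e|\le C\lambda^{-\mu}B_e$. For $r\le\frac12$, we have $F-F^*=O(\lambda^{\nu-\alpha})$, and the cutoff changes $L_4B_e$ by $O(1)$. For $r\ge\frac12$, we have $\mathcal LB_e=O(\zeta)$. Therefore

$$\mathcal LB_e\ge(c\lambda^{p-\alpha}-C)B_e.$$

For $e\in\{q-\mu,h-\mu\}$ we have $e+b<q$, because $\delta+b<\mu$. So we may define

$$\mathcal B_e=\ell^{\nu-b}B_{e+b}+\varphi B_e\approx\lambda^e\zeta\,(w+\varphi).$$

We have $\partial_t\ell^{\nu-b}=(b-\nu)\ell^{-\mu}\ell^{\nu-b}$ and $|\varphi'|\le\ell^{-\mu-2\nu}$. With (5.9), this gives, for small $\ell_0$,

$$\mathcal L\mathcal B_e\ge c\,\Theta\,\mathcal B_e. \tag{5.10}$$

*Comparison.* Differentiating (2.2) in time gives

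$$
\begin{aligned}
\mathcal LK_t&=-2aK_t-a_t(D+2)K-\rho_t(L_4+F)K-\rho F_tK,\\
\mathcal LJ_t&=-aJ_t-a_t(D+1)J-\rho_t(L_4+F)J-\rho F_tJ+2\omega K_t-\omega^2\rho_t,
\end{aligned}
$$

where $a_t=(J_t-a\rho_t)/\rho$. Subtract the corresponding identities for the approximate solution. By $N\le\eta$, (5.3) and (5.6),

$$
\begin{aligned}
|\mathcal L\hat K_t|&\le C\lambda^{-\mu}|\hat K_t|+C\lambda^{q-p}|\hat J_t|+C\lambda^{q-\mu}\zeta\,(\lambda^{p-\alpha+\nu}+\ell^{-\mu}),\\
|\mathcal L\hat J_t|&\le C\lambda^{-\mu}|\hat J_t|+C\lambda^{q-p}|\hat K_t|+C\lambda^{h-\mu}\zeta\,(\lambda^{p-\alpha+\nu}+\ell^{-\mu}).
\end{aligned}
$$

By (3.2), the coupling terms have the sizes

$$\lambda^{q-p}\mathcal B_{h-\mu}\approx\lambda^{-\mu}\mathcal B_{q-\mu},\qquad \lambda^{q-p}\mathcal B_{q-\mu}\approx\lambda^{p-\alpha}\mathcal B_{h-\mu}.$$

Let $m_K=\sup|\hat K_t|/\mathcal B_{q-\mu}$ and $m_J=\sup|\hat J_t|/\mathcal B_{h-\mu}$. Both are finite by Lemma 2.2. The comparison principle for $\mathcal L$, together with (5.5), (5.9) and (5.10), yields

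$$m_K\le C+o(1)(m_K+m_J),\qquad m_J\le C+Cm_K+o(1)\,m_J.$$

Hence both are bounded. This proves (5.8).

**Step 3: the core.** Choose any sequence of times $t'\in[t_0,\bar t\,]$, and let $s'=-\log\ell(t')$. With $\ell(t)=e^{-s'-s}$, define

$$(\tilde R,\tilde H,\tilde S,\tilde\Phi)(y,s)=e^{\nu s'}\big(\ell^{-p}\hat\rho,\ \ell^{-h}\hat J,\ \ell^{-q}\hat K,\ \ell^\alpha\chi\hat F\big)(\ell y,t).$$

Since $N\le\eta$, these functions are bounded by $Ce^{-\nu s}\langle y\rangle^{e+\nu}$, with $e=p,h,q,-\alpha$ respectively. Their spatial derivatives are locally bounded to the orders appearing in $N$.

By (5.6), (5.7) and (5.8), they are equicontinuous in $s$, locally in $(y,s)$ and up to the endpoints. Also $\|\tilde\Phi\|_{2,\nu-\alpha}\le Ce^{-\nu s}$, and $X^2_{\nu-\alpha}$ embeds compactly in the first factor of $\mathcal X$.

Along a subsequence, the $s$-intervals therefore converge to a closed interval containing $0$. The functions converge locally uniformly, and the states converge in $\mathcal X$, including at any finite endpoint.

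We check that the limit is a $\nu$-solution. On bounded sets of $y$, the perturbation has relative size $O(\ell^\nu)$, so quadratic terms vanish in the limit. The terms dropped in deriving (3.3)–(3.5), and the cutoff errors, have relative size $O(\ell^{2\delta})=o(\ell^\nu)$. For the terms $J_t$ and $K_t$, this follows from (5.8). The nonlocal terms converge by the growth bounds.

So the limit satisfies (4.1) and (4.2). It satisfies (4.3) by (5.7) and (5.8).

At a finite left endpoint, its state lies in $E$ by (5.4). At a finite right endpoint, its state lies in $\ker\Pi$ by hypothesis. By Proposition 4.1 the limit is zero.

Taking $t'=t_0$ shows that $\xi\to0$. Hence $N(t_0)\to0$. Define

$$\mathsf e(r,t)=\frac{|\hat\rho|}{\lambda^{p+\nu}}+\frac{|\hat J|}{\lambda^{h+\nu}\zeta}+\frac{|\hat K|}{\lambda^{q+\nu}\zeta}.$$

Since the times $t'$ were arbitrary, for each fixed $A\ge1$ we have

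$$\sup\{\mathsf e(r,t):\ t_0\le t\le\bar t,\ r\le A\ell(t)\}\to0. \tag{5.11}$$

**Step 4: the exterior.** Fix $A$, and take $\ell_0<1/A$. Suppose $r>A\ell(t)$. Let $t_r\ge t_0$ be the first time at which $A\ell\le r$. Then $\mathsf e(r,t_r)=o(1)$, either by (5.11) or because $N(t_0)\to0$.

On $[t_r,t]$ we have $\lambda\approx\min(1,r)$ and $\ell\le\lambda/A$. Integrate (5.6) and (5.8) in time at fixed $r$, using (5.7):

$$\mathsf e(r,t)\le o(1)+C\int_{t_r}^t\lambda^{-\mu-\nu}(w+\varphi)\,dt\le o(1)+CA^{b-\nu-\mu}.$$

The constant $C$ is independent of $A$, and $b<\mu$. Letting $\ell_0\to0$ and then $A\to\infty$ gives $\sup\mathsf e\to0$. By interpolation with Step 1, the first three norms in $N$ tend to zero, uniformly in time.

**Step 5: the transported quantity.** Let $v=ar$. By Step 4 and (5.3),

$$(\partial_t+v\partial_r)\hat F=G,\qquad \lambda^i|\partial_r^iG|\le C\lambda^{\nu-\alpha-\mu}\big(o(1)+\lambda^{2\delta-\nu}\big)\quad(i\le2).$$

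Differentiating, we get

$$(\partial_t+v\partial_r+v_r)\hat F_r=G_r,\qquad (\partial_t+v\partial_r+2v_r)\hat F_{rr}=G_{rr}-v_{rr}\hat F_r.$$

Here $|a|+|v_r|+\lambda|v_{rr}|\le C\lambda^{-\mu}$.

Along a characteristic, $y=r/\ell$ satisfies $dy/ds=(1+\ell^\mu a)y\ge cy$, because $1+H/R\approx1$. Since $H(0)>0$, there is a fixed $y_0>0$ such that $v_r>0$ for $y\le y_0$.

So each characteristic has at most two phases. In the first, $y\le y_0$, $\lambda\approx\ell$ and $v_r>0$. In the second, $y\ge y_0$ grows exponentially in $s$. There $\int\lambda^{-\mu}dt\le C$, so $r$ and $\lambda$ change only by bounded factors.

It follows that, along any characteristic, for $t''\le t$ and any fixed $\kappa>0$,

$$\exp\Big(-\int_{t''}^tv_r\Big)\le C,\qquad \lambda(t)\le C\lambda(t''),\qquad \int_{t_0}^t\Big(\frac{\lambda(t)}{\lambda(t'')}\Big)^\kappa\lambda(t'')^{-\mu}dt''\le C.$$

The last integral becomes $o(1)$ if we insert the factor $\lambda(t'')^{2\delta-\nu}$. Indeed, for any $\tau>0$, the part with $\lambda\le\tau$ is at most $C\tau^{2\delta-\nu}$, and the rest is at most $C_\tau|t_0|$.

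Apply Duhamel's formula to $\partial_r^i\hat F$, successively for $i=0,1,2$, with $\kappa=\alpha-\nu+i$. Since $N(t_0)\to0$, we get $\|\hat F\|_{2;\lambda^{\nu-\alpha}}\to0$, uniformly in time. ∎

### 5.3. Proof of Theorem 1.1

By Proposition 5.1, we can fix $\ell_0$ so small that the following implication holds for every $\bar t\in[t_0,0)$:

$$|\xi|\le1,\quad \sup_{[t_0,\bar t]}N\le\eta,\quad \Pi z(\bar t\,)=0\qquad\Longrightarrow\qquad |\xi|\le\tfrac12,\quad \sup_{[t_0,\bar t]}N\le\tfrac\eta2. \tag{5.12}$$

By (5.4), we may also assume that $|\ell_0^{-\nu}\Pi z(t_0)-\xi|\le|\xi|/2$.

Let $\mathcal O$ be the set of $(\xi,\bar t\,)\in E\times[t_0,0)$ such that $|\xi|<1$ and the solution exists on $[t_0,\bar t\,]$ with $N<\eta$. By Lemma 2.2, $\mathcal O$ is relatively open. By the continuation criterion, at every point of its relative closure the solution exists up to $\bar t$, with $N\le\eta$.

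The map $(\xi,\bar t\,)\mapsto\Pi z(\bar t\,)\in E$ is continuous on this closure. By (5.12), it has no zero on the relative boundary of $\mathcal O$. Its Brouwer degree on the slice of $\mathcal O$ at time $\bar t$ is therefore independent of $\bar t$.

The slice at $t_0$ contains $\xi=0$. On it, the map $\ell_0^{-\nu}\Pi z(t_0)$ is linearly homotopic to the identity without boundary zeros. So the degree is $1$, and every slice is nonempty.

Take $\bar t_k\uparrow0$ and $(\xi_k,\bar t_k)\in\mathcal O$, and pass to a subsequence along which $\xi_k$ converges. By Lemma 2.2, the solution with the limiting parameter exists on $[t_0,0)$ and satisfies $N\le\eta$ throughout.

For this solution, $\rho\approx\lambda^p$ and $|u|\le Cr\lambda^{q-p}\zeta\le C$. At the origin,

$$\rho(0,t)=\ell^p\big(1+O(\ell^\nu)\big),\qquad \operatorname{curl}u(0,t)=\frac{2K(0,t)}{\rho(0,t)}=2\ell^{-\mu-\delta}\big(1+O(\ell^\nu)\big).$$

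For $t<0$ the solution lies in $\mathcal S$, so $u\in H^k$ for every $k$. Integrating $\rho_t=-\operatorname{div}j$ gives $\rho-1\in H^k$. Translating time by $T=|t_0|$ completes the proof. ∎
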